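\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\allowdisplaybreaks

\title{Second order Poincar\'e inequality and Berry--Esseen bounds for determinantal point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On the Poisson space, second order Poincar\'e inequalities control the distance of a functional to the normal law by its first two difference operators.
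We establish this theory for determinantal point processes with an arbitrary Hermitian kernel, with no assumption of decay, smoothness or stationarity.
First, we prove a second order Poincar\'e inequality with absolute constants.
Second, we prove that a sum of $n$ stabilizing geometric scores with variance $\sigma^2$ is, after standardization, within $Cn/\sigma^3$ of the normal law in the Kolmogorov and Wasserstein distances. For variances of volume order this is the optimal rate $n^{-1/2}$.
The proofs rest on a covariance formula, obtained by rotating two independent copies of the process in the fermionic Fock space.
The results apply to uniform spanning trees, to geometric graphs built on the Ginibre process or on a free Fermi gas, and to the level spacings of random unitary matrices.
\end{abstract}

\section{Introduction}

Determinantal point processes (\cite{HKPV}, \cite{lyons}, \cite{macchi}) are the basic models for random configurations of repelling points. The probability of finding points near $x_1,\dots,x_q$ is given by the determinant of a kernel $K(x_i,x_j)$. Examples include the eigenvalues of unitary and Ginibre random matrices, free Fermi gases and uniform spanning trees.

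This paper develops the Malliavin--Stein method for these processes. For every Hermitian kernel we obtain
$(i)$ a second order Poincar\'e inequality whose constants do not depend on the kernel (Theorem~\ref{thm:second});
$(ii)$ Berry--Esseen bounds of optimal order for stabilizing functionals, which involve the kernel only through the intensity measure and the variance (Theorem~\ref{thm:BE});
$(iii)$ as an application, the exact rate in Soshnikov's central limit theorem \cite{sosh98} for the level spacings of random unitary matrices (Corollary~\ref{cor:CUE}).

Flint, Privault and Torrisi \cite{FPT} used a Clark--Ocone formula to carry the Poincar\'e and transportation cost inequalities from the Poisson space to temporal point processes with a Papangelou conditional intensity. Their Poincar\'e inequality requires a global smallness condition on the interaction. For determinantal processes, inequalities of this first order type follow from negative dependence (\cite{ALOV}, \cite{PP}). They bound the size of the fluctuations but do not identify their law.

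This is the purpose of second order Poincar\'e inequalities. They were introduced on the Gaussian space in \cite{chatterjee} and \cite{NPR}, and on the Poisson space in \cite{LPS}, where they have become the standard route to optimal rates in stochastic geometry (\cite{LSY}, \cite{TY}). Normal approximation bounds are also known for processes with a Papangelou intensity \cite{torrisi} and for Gibbs processes dominated by a subcritical Poisson model \cite{HOS}. These do not apply to the sine or Ginibre processes, which have no Papangelou intensity.

For determinantal processes, linear statistics can be treated by explicit cumulant formulas \cite{sosh02}. The general results on nonlinear functionals rely instead on spatial mixing. Central limit theorems without rates are proved in \cite{PDL} for finite range functionals and polynomially decaying kernels, and in \cite{BYY} for stabilizing functionals and rapidly decaying kernels. Under rapid decay, rates are obtained in \cite{fenzl} with a polynomial loss, and in \cite{CRX} and \cite{CX} with logarithmic losses. To our knowledge, no second order Poincar\'e inequality was known for determinantal processes, the rate $n^{-1/2}$ for stabilizing functionals was open even for the Ginibre process, and no general rate was available for slowly decaying kernels such as the sine kernel.

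Our main tool is a covariance formula (Theorem~\ref{thm:cov}), which plays the role of the Clark--Ocone formula in \cite{FPT} and of Mehler's formula in \cite{LPS}. The law of a determinantal process is the squared modulus of a vector in the fermionic Fock space (\cite{lyons}, \cite{lytvynov}, \cite{macchi}). The vector describing two independent copies is invariant under a rotation which mixes the copies. This rotation is not a transformation of random configurations, but it is local in space and it does not depend on the kernel. Fermionic Mehler formulas are classical (see \cite{CL}), and Ben Efraim and Lust-Piquard \cite{BL} used a rotation in a fermionic algebra to prove Poincar\'e inequalities on the discrete cube.

In Stein's method the kernel then enters through one contraction. Taking absolute values there would require $K(x,\cdot)\in L^1$. However, the terms of the contraction anticommute at a distance, so only the $L^2$ norm of $K(x,\cdot)$ is needed, and its square is at most $K(x,x)$. This is why no decay is assumed. Unbounded scores and unbounded ranges are handled by a decomposition over dyadic scales. The Kolmogorov bound combines a commutator estimate with the recursive smoothing argument of Bolthausen \cite{bolthausen}.

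Section~\ref{sec:prelim} contains preliminaries on determinantal processes and on the Fock space. The results are stated in Section~\ref{sec:results} and proved in Section~\ref{sec:proofs}. Two technical lemmas are proved in the appendix.

\section{Preliminaries on point processes}\label{sec:prelim}

Let $E$ be a complete separable metric space and $\nu$ a Borel measure which is finite on bounded sets. A configuration is a set $\omega\subset E$ with finitely many points in each bounded set, and a functional is a real measurable function of $\omega$. We write $\omega\cup x$ and $\omega\setminus x$ for $\omega\cup\{x\}$ and $\omega\setminus\{x\}$, and we set
\[
D_xF(\omega):=F(\omega\cup x)-F(\omega),\qquad D^2_{x,y}F:=D_xD_yF,\qquad
\Gamma_qF(\omega):=\sum_{x\in\omega}|D_xF(\omega\setminus x)|^q .
\]

\subsection{Determinantal point processes}

Let $K$ be a self-adjoint, locally trace class operator on $L^2(E,\nu)$ with $0\le K\le1$. The determinantal point process $N$ with kernel $K$ has correlation functions $\det(K(x_i,x_j))_{i,j\le q}$ and intensity measure $\rho(\d x):=K(x,x)\,\nu(\d x)$. If $\rho(W)<\infty$, then $|N\cap W|$ has the law of a sum of independent Bernoulli variables (\cite[Theorem~7]{HKPV}), and so it satisfies Chernoff's bounds.

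Inside expectations we write $F$ for $F(N)$. If $\sigma^2:=\Var(F)\in(0,\infty)$, we denote by $d_{\rm W}(F)$ and $d_{\rm K}(F)$ the $1$-Wasserstein and the Kolmogorov distances between $(F-\E F)/\sigma$ and a standard normal variable $Z$.

The next standard lemma, proved in the appendix, reduces our results to the case of projections.

\begin{Lemma}\label{le:reduction}
Let $\rho(W)<\infty$. There are determinantal processes $N_m$, $m\ge1$, on the disjoint union of $W$ and a finite set, whose kernels are orthogonal projections of finite rank, such that the law of $N_m\cap W$ converges to that of $N\cap W$ in total variation and its intensity measure increases to $\rho|_W$.
\end{Lemma}

\subsection{Two independent copies in the fermionic Fock space}

In the rest of this section $K(x,y)=\sum_{j\le m}\varphi_j(x)\overline{\varphi_j(y)}$, with $\varphi_1,\dots,\varphi_m$ orthonormal. We set
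\[
k_x:=K(\cdot,x),\qquad \kappa(x):=\|k_x\|=K(x,x)^{1/2}.
\]
Inner products are antilinear in the first argument, $[A,B]:=AB-BA$ and $\{A,B\}:=AB+BA$. We refer to \cite[Section~5.2]{BR} for the basic facts on Fock spaces.

A point of $\widehat E:=E\times\{1,2\}$ has a position and a label, and a configuration on $\widehat E$ is a pair $(\omega,\omega')$. Let $\FF$ be the orthogonal sum over $q\ge0$ of the spaces of antisymmetric functions in $L^2(\widehat E^q)$. Functions of $(\omega,\omega')$ act on $\FF$ by multiplication, and a functional $F$ on $E$ acts as $F(\omega)$. We only use vectors with a bounded number of particles, and functionals which are bounded on configurations of bounded size, so no questions of domain arise.

For $\Psi$ with $q$ particles, $x\in E$ and $\psi\in L^2(E)$, the annihilation operators are
\[
(a_x\Psi)(z_1,\dots,z_{q-1}):=\sqrt q\,\Psi((x,1),z_1,\dots,z_{q-1}),\qquad
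a(\psi):=\int\overline{\psi(x)}\,a_x\,\nu(\d x),
\]
and $a'_x$, $a'(\psi)$ are defined likewise with label $2$. Annihilation operators anticommute with each other, and
\[
\{a(\psi_1),a(\psi_2)^*\}=\langle\psi_1,\psi_2\rangle,\qquad \{a(\psi_1),a'(\psi_2)^*\}=0,\qquad \|a(\psi)\|=\|\psi\|.
\]
For non-negative functionals $X_x$, the definition of $a_x$ gives
\begin{equation}\label{eq:mecke}
\int\langle a_x\Psi,X_xa_x\Psi\rangle\,\nu(\d x)=\Bigl\langle\Psi,\sum_{x\in\omega}X_x(\omega\setminus x)\,\Psi\Bigr\rangle .
\end{equation}
We define
\[
\nabla_xF:=[a_x,F]=D_xF\,a_x,\qquad \partial_\psi F:=[a(\psi),F]=\int\overline{\psi(x)}\,\nabla_xF\,\nu(\d x),
\]
and regard $\nabla F$ as an operator from $\FF$ to $L^2(E;\FF)$. By \eqref{eq:mecke}, $(\nabla F)^*\nabla F=\Gamma_2F$. On $u=(u_x)_{x\in E}\in L^2(E;\FF)$, the kernel $K$ acts in the variable $x$, while operators on $\FF$ act on each $u_x$. We have
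\begin{equation}\label{eq:secondgrad}
\{a_y,\nabla_xF\}=D^2_{x,y}F\,a_ya_x,\qquad\{a'_y,\nabla_xF\}=0.
\end{equation}

Let $\Phi$ be the Slater determinant obtained by applying $\prod_ja(\varphi_j)^*\prod_ja'(\varphi_j)^*$ to the vacuum. Then $|\Phi|^2$ is the density of a pair $(N,N')$ of independent copies of $N$, that is, $\langle\Phi,X\Phi\rangle=\E[X(N,N')]$. Moreover,
\begin{equation}\label{eq:slater}
a(\psi)\Phi=0\ \text{ if }K\psi=0,\qquad a_x\Phi=a(k_x)\Phi,\qquad a_ya_x\Phi=a(k_y)a(k_x)\Phi,
\end{equation}
and similarly for longer products and for label $2$.

\subsection{Rotating the two copies}

For $\theta\in[0,\pi/2]$, let $U=U_\theta$ be the unitary operator on $\FF$ which applies the rotation of angle $\theta$ to the label variable of every particle. Thus
\[
Ua(\psi)U^*=\cos\theta\,a(\psi)+\sin\theta\,a'(\psi),\qquad
Ua'(\psi)U^*=-\sin\theta\,a(\psi)+\cos\theta\,a'(\psi).
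\]
Since rotations have determinant one, $U\Phi=\Phi$.

The operator $U$ does not move particles. In particular, it preserves the law of the positions under $|\Psi|^2$. Also, if $F$ depends only on the points in a set $S$, then $UFU^*$ acts only on the labels of the particles in $S$.

\section{Main results}\label{sec:results}

Unless otherwise stated, $N$ is a determinantal process with an arbitrary self-adjoint, locally trace class kernel $0\le K\le1$.

\subsection{Second order Poincar\'e inequality}

\begin{Theorem}\label{thm:second}
Let $F$ depend only on the points in a set $W$ with $n:=\rho(W)<\infty$, and let $\sigma^2:=\Var(F)>0$. Assume that there are constants $\alpha,\beta$ and a measurable function $h$ such that, for all $x,y$ and $\omega$,
\begin{equation}\label{eq:hyp}
|D_xF(\omega)|\le\alpha,\qquad|D^2_{x,y}F(\omega)|\le h(x,y),\qquad\int h(x,z)\,\rho(\d z)\le\beta .
\end{equation}
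Then
\[
d_{\rm W}(F)\le20\,(\alpha+\beta)^2\,\frac{\sqrt n}{\sigma^2}+2\,\alpha^3\,\frac n{\sigma^3}.
\]
\end{Theorem}

\begin{remark}
The functional need not be a sum of local terms. The bound has the same shape as the Poisson bound of \cite{LPS}, with $\rho$ as the intensity measure. Unlike that bound, it uses uniform estimates on the difference operators rather than moments. Geometric functionals with unbounded differences are covered by Theorem~\ref{thm:BE}.
\end{remark}

\begin{remark}\label{re:optimal}
If $\sigma^2\ge cn$, the bound is of order $n^{-1/2}$. This order cannot be improved, here or in Theorem~\ref{thm:BE}. Indeed, let $F$ be integer-valued with $\sigma\ge1$. Its standardization lives on a lattice of mesh $1/\sigma$ and, by Chebyshev's inequality, has an atom of mass at least $c/\sigma$. Both distances are therefore at least $c'/\sigma$.
\end{remark}

The following consequence holds on any graph, with no bound on the degrees.

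\begin{Corollary}[Uniform spanning trees]\label{cor:UST}
Let $N$ be the uniform spanning tree of a finite connected graph with vertex set $V$, and let $\delta:=\max_v\E[\deg_N(v)]$. Let $F:=\sum_{v}\phi_v(\deg_N(v))$, where each $\phi_v$ is $1$-Lipschitz, and assume $\sigma^2:=\Var(F)>0$. Then $d_{\rm W}(F)\le C\delta^2|V|/\sigma^3$, where $C$ is an absolute constant.
\end{Corollary}

For instance, $F$ may be the number of leaves. On vertex-transitive graphs we have $\delta<2$.

\subsection{Berry--Esseen bounds for geometric functionals}

Here $E=\R^d$ and $\nu$ is arbitrary, so processes on a lattice or in a bounded window are included. Cubes are half-open and parallel to the axes. For $i\in\mathbb Z^d$ we set $Q_{i,r}:=i+[-r,r)^d$.

Fix constants $c_0,r_0,p\ge1$ and integers $M\ge1$, $k_0\ge0$. A \emph{scale} is a number $r\in\{r_0,2r_0,4r_0,\dots\}$. We partition $Q_{i,r}$ into subcubes of side $r/M$, and call a subcube \emph{heavy} if its $\rho$-measure is at least $r^d/c_0$. A configuration is \emph{$(i,r)$-regular} if it has at least $k_0$ points in each heavy subcube of $Q_{i,r}$. We consider functionals $\xi_i$, indexed by a finite set $I\subset\mathbb Z^d$, under the following assumptions.
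\begin{itemize}
\item[(A1)] $\rho(Q)\le c_0\ell^d$ for every cube $Q$ of side $\ell\ge1$.
\item[(A2)] For every $i\in I$, every scale $r$ and every $(i,r)$-regular configuration $\omega$,
\[
\xi_i(\omega)=\xi_i(\omega\cap Q_{i,r})\qquad\text{and}\qquad|\xi_i(\omega)|\le c_0\bigl(r+|\omega\cap Q_{i,r}|\bigr)^p .
\]
\end{itemize}
Assumption (A2) is a deterministic form of stabilization: a score is determined locally as soon as there is no large hole around it. The case $k_0=0$ is that of finite range scores.

\begin{Theorem}\label{thm:BE}
Assume {\rm(A1)} and {\rm(A2)}. Let $F:=\sum_{i\in I}\xi_i$ and $n:=|I|$. Then $\sigma^2:=\Var(F)\le Cn$ and, if $\sigma>0$,
\[
d_{\rm K}(F)+d_{\rm W}(F)\le C\,\frac{n}{\sigma^3},
\]
where $C$ depends only on $d,c_0,r_0,p,M$ and $k_0$.
\end{Theorem}

Thus a central limit theorem holds whenever $\sigma^2/n^{2/3}\to\infty$, and its rate is $n^{-1/2}$ whenever $\sigma^2\ge cn$.

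\begin{Corollary}[Geometric graphs]\label{cor:geom}
Let $\rho$ be a positive multiple of Lebesgue measure, and let $W$ be a union of $n$ cubes $i+[0,1)^d$, $i\in\mathbb Z^d$. Let $F:=\sum_{x\in N\cap W}\xi(x,N)$, where $\xi(x,\omega)$ is one of the following:
\begin{itemize}
\item[(a)] a function of the points within a fixed distance of $x$, bounded by a polynomial in their number;
\item[(b)] the total length of the edges at $x$ in the $k$-nearest neighbour graph;
\item[(c)] the surface measure of the boundary of the Voronoi cell of $x$.
\end{itemize}
Then the conclusion of Theorem~\ref{thm:BE} holds, with $C$ depending only on $d$, $\xi$ and the intensity.
\end{Corollary}

Case (a) contains subgraph and component counts in random geometric graphs. The corollary applies to the sine process and to the free Fermi gas in any dimension, whose kernels are not integrable. For the Ginibre--Voronoi tessellation, it removes the logarithmic loss present in \cite{CRX}.

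As in the Poisson case, lower bounds on the variance have to be checked separately. We do so in one classical example.

\begin{Corollary}[Level spacings]\label{cor:CUE}
Fix $s>0$. Let $F_n$ be the number of spacings between consecutive eigenangles of a Haar distributed $n\times n$ unitary matrix which exceed $2\pi s/n$. There are $c,C>0$, depending only on $s$, such that for all large $n$
\[
cn\le\Var(F_n)\le n\qquad\text{and}\qquad\frac c{\sqrt n}\le d_{\rm K}(F_n)\le\frac C{\sqrt n}.
\]
\end{Corollary}

\subsection{Covariance formula}

\begin{Theorem}\label{thm:cov}
Let $K$ be a projection of finite rank. In the notation of Section~\ref{sec:prelim},
\begin{equation}\label{eq:cov}
\Cov(G,F)=2\int_0^{\pi/2}\bigl\langle\nabla G\,\Phi,\,(1-K)\,U_\theta\nabla F\,\Phi\bigr\rangle\sin\theta\,\d\theta .
\end{equation}
For any $\Psi\in\FF$ and any orthonormal basis $(e_l)$ of the range of $1-K$,
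\begin{equation}\label{eq:dual}
|\langle(G-\E G)\Phi,\Psi\rangle|^2\le\Var(G)\sum_l\|a(e_l)\Psi\|^2 .
\end{equation}
Finally, with $\mathcal E(F):=\|(1-K)\nabla F\,\Phi\|^2$ and $0/0:=0$,
\begin{equation}\label{eq:poincare}
\frac{\mathcal E(F)^2}{\E[\Gamma_2F]+\E\bigl[\sum_{x\ne y\in N}|D^2_{x,y}F(N\setminus\{x,y\})|^2\bigr]}\le\Var(F)\le\mathcal E(F)\le\E[\Gamma_2F].
\end{equation}
\end{Theorem}

\begin{remark}
By Lemma~\ref{le:reduction}, the bound $\Var(F)\le\E[\Gamma_2F]$ extends to all kernels, for bounded local $F$. If $N$ has a Papangelou intensity $\pi$, its right-hand side equals $\E\int\pi_x|D_xF|^2\,\nu(\d x)$, so this is the inequality of \cite{FPT} with constant one. On a finite space it also follows from \cite{ALOV}. The lower bound in \eqref{eq:poincare} is a counterpart of the reverse Poincar\'e inequality of Schulte and Trapp \cite{ST}.
\end{remark}

\section{Proofs of the main results}\label{sec:proofs}

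Theorem~\ref{thm:cov} is proved last, independently of the other results.

\subsection{Proof of Theorem~\ref{thm:second}}

We need two preliminary results, which will also be used for Theorem~\ref{thm:BE}. Let $K$ be a projection of finite rank. Given functionals $F,G$ and an angle $\theta$, we define elements of $L^2(E;\FF)$ by
\[
u^F:=(1-K)U\nabla F\,\Phi,\qquad v^{F,y}_x:=U\,D^2_{x,y}F\,a_ya_x\Phi,\qquad
(H_Gu)_y:=a_y(\nabla G)^*u+(\nabla G)^*a_yu .
\]
The quantity
\[
V_\theta(G,F):=\|H_Gu^F\|+\Bigl(\int\|(\nabla G)^*(1-K)v^{F,y}\|^2\,\nu(\d y)\Bigr)^{1/2}
\]
is subadditive in each argument. Note that $\|u^F\|^2\le\E[\Gamma_2F]$, and that
\begin{equation}\label{eq:split}
u^F_x=U\nabla_xF\,\Phi-U\partial_{k_x}F\,\Phi,\qquad
(\nabla G)^*(1-K)v=(\nabla G)^*v-\int(\partial_{k_x}G)^*v_x\,\nu(\d x).
\end{equation}

\begin{Proposition}\label{prop:stein}
Let $\E F=0$ and $\sigma^2:=\Var(F)>0$. For $g\in C^1(\R)$ with bounded derivative, set
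\[
\Delta_x(\omega):=D_x(g(F))(\omega)-g'(F(\omega\cup x))\,D_xF(\omega).
\]
Then
\begin{equation}\label{eq:stein}
\bigl|\E[Fg(F)-\sigma^2g'(F)]\bigr|\le2\sup_\theta\Bigl(\|g'\|_\infty V_\theta(F,F)+\int|\langle\Delta_xa_x\Phi,u^F_x\rangle|\,\nu(\d x)\Bigr).
\end{equation}
In particular,
\begin{equation}\label{eq:steinW}
d_{\rm W}(F)\le\frac2{\sigma^2}\sup_\theta V_\theta(F,F)+\frac2{\sigma^3}\sqrt{\E[\Gamma_2F]\,\E[\Gamma_4F]}.
\end{equation}
\end{Proposition}

\begin{Lemma}\label{le:calculus}
$(i)$ We have $(H_Gu)_y=0$ if $D_yG\equiv0$, and
\[
\|H_Gu\|^2\le2\int\bigl\langle u_x,\bigl((D_xG)^2+\Theta_x\bigr)u_x\bigr\rangle\,\nu(\d x),
\]
where
\[
\Theta_x(\omega):=\sum_{y\in\omega}|D^2_{x,y}G(\omega\setminus y)|\,\Lambda_y((\omega\setminus y)\cup x),\qquad
\Lambda_y(\omega):=\sum_{z\in\omega}|D^2_{z,y}G(\omega\setminus z)|.
\]
$(ii)$ If $F$ satisfies the first two bounds in \eqref{eq:hyp} with $h$ symmetric, then
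\[
\|\partial_\psi F\,\Psi\|^2+\|(\partial_\psi F)^*\Psi\|^2\le\int|\psi(x)|^2\Bigl(\alpha^2\|\Psi\|^2+2\alpha\int h(x,y)\|a_y\Psi\|^2\,\nu(\d y)\Bigr)\nu(\d x).
\]
\end{Lemma}

The proposition is proved at the end of this subsection, and the lemma in the appendix.

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Since $|F-F(\emptyset)|\le\alpha|N\cap W|$, the mean and the variance of $F$ converge along the approximation of Lemma~\ref{le:reduction}. So we may assume that $K$ is a projection of finite rank. We may also assume that $h$ is symmetric, is at most $2\alpha$, and vanishes outside $W\times W$.

For $\Psi\in\FF$, let $\varrho_q^\Psi(y_1,\dots,y_q)$ be the sum of $\|b_1\cdots b_q\Psi\|^2$ over all choices $b_j\in\{a_{y_j},a'_{y_j}\}$. These are the correlation functions of the positions under $|\Psi|^2$. Let $[\Psi]$ be the least constant such that
\[
\varrho^\Psi_q(y_1,\dots,y_q)\le[\Psi]^2\prod_{j\le q}2\kappa(y_j)^2\qquad\text{almost everywhere, for all }q\ge0.
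\]
This is a norm, with $\|\Psi\|\le[\Psi]$, $[U\Psi]=[\Psi]$ and $[G\Psi]\le\sup|G|\,[\Psi]$. By \eqref{eq:slater},
\[
[\Phi]\le1,\qquad[a_x\Phi]\le\kappa(x),\qquad[a_ya_x\Phi]\le\kappa(x)\kappa(y).
\]
We claim that
\begin{equation}\label{eq:dom}
\|(\partial_\psi F)^*\Psi\|\le(\alpha+2\beta)\|\psi\|[\Psi],\qquad[\partial_\psi F\,\Psi]\le(\alpha+2\beta)\|\psi\|[\Psi].
\end{equation}
The first bound follows from Lemma~\ref{le:calculus}$(ii)$, as $\alpha^2+4\alpha\beta\le(\alpha+2\beta)^2$. For the second, note that $b_1\cdots b_q\,\partial_\psi F=\pm\,\partial_\psi\widetilde F\,b_1\cdots b_q$, where $\widetilde F(\omega)$ is the value of $F$ at $\omega$ augmented by those $y_j$ with $b_j=a_{y_j}$. The functional $\widetilde F$ also satisfies \eqref{eq:hyp}. So it suffices to apply Lemma~\ref{le:calculus}$(ii)$ to $b_1\cdots b_q\Psi$ and to sum over the choices of the $b_j$.

Write $u=u^F$ and $v^y=v^{F,y}$. By \eqref{eq:split} and \eqref{eq:dom},
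\[
[u_x]\le2(\alpha+\beta)\kappa(x),\qquad[v_x^y]\le h(x,y)\kappa(x)\kappa(y).
\]
For $G=F$ we have
\[
\Theta_x(\omega)\le\sum_{y\in\omega}h(x,y)^2+\sum_{y\ne z\in\omega}h(x,y)h(z,y),
\]
and so $\langle u_x,\Theta_xu_x\rangle\le(4\alpha\beta+4\beta^2)[u_x]^2$. Lemma~\ref{le:calculus}$(i)$ then gives
\begin{equation}\label{eq:T1}
\|H_Fu\|^2\le2(\alpha+2\beta)^2\int_W[u_x]^2\,\nu(\d x)\le32(\alpha+\beta)^4n .
\end{equation}
Next, $v^y=0$ for $y\notin W$, and by \eqref{eq:dom}
\begin{equation}\label{eq:T2}
\int\|(\partial_{k_x}F)^*v^y_x\|\,\nu(\d x)\le(\alpha+2\beta)\beta\,\kappa(y).
\end{equation}
Finally, fix $y$ and let $L(\omega):=2\alpha+\sum_{z\in\omega}h(z,y)$. Since $\sum_{x\in\omega}h(x,y)/L(\omega\setminus x)\le1$, relation \eqref{eq:mecke} gives $\int h(x,y)\|L^{-1/2}a_x\Psi\|^2\nu(\d x)\le\|\Psi\|^2$ for every $\Psi$. We apply the Cauchy--Schwarz inequality to $\langle(\nabla F)^*v^y,\Psi\rangle=\int\langle v^y_x,D_xF\,a_x\Psi\rangle\,\nu(\d x)$ and obtain
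\begin{equation}\label{eq:T3}
\|(\nabla F)^*v^y\|^2\le\alpha^2\int_{\{h(\cdot,y)>0\}}\frac{\langle v^y_x,Lv^y_x\rangle}{h(x,y)}\,\nu(\d x)\le2\alpha^2(\alpha+\beta)\beta\,\kappa(y)^2 .
\end{equation}
By \eqref{eq:split} and \eqref{eq:T1}--\eqref{eq:T3},
\[
V_\theta(F,F)\le(\sqrt{32}+2+\sqrt2)(\alpha+\beta)^2\sqrt n\le10(\alpha+\beta)^2\sqrt n .
\]
Since $\E[\Gamma_qF]\le\alpha^qn$, the theorem follows from \eqref{eq:steinW}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stein}]
Let $T_\theta:=(\nabla F)^*(1-K)U\nabla F\,U^*$, so that $T_\theta\Phi=(\nabla F)^*u^F$. We have $\nabla_x(g(F))=\nabla_xF\,g'(F)+\Delta_xa_x$. Applying \eqref{eq:cov} with $G=g(F)$ and with $G=F$, we find
\[
\E[Fg(F)-\sigma^2g'(F)]=2\int_0^{\pi/2}\Bigl(\bigl\langle(g'(F)-\E g'(F))\Phi,T_\theta\Phi\bigr\rangle+\int\langle\Delta_xa_x\Phi,u^F_x\rangle\,\nu(\d x)\Bigr)\sin\theta\,\d\theta .
\]
Since $a(e_l)\Phi=0$, inequality \eqref{eq:dual} and Bessel's inequality bound the first inner product by
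\[
\|g'\|_\infty\Bigl(\sum_l\|[a(e_l),T_\theta]\Phi\|^2\Bigr)^{1/2}\le\|g'\|_\infty\Bigl(\int\|[a_y,T_\theta]\Phi\|^2\,\nu(\d y)\Bigr)^{1/2}.
\]
By \eqref{eq:secondgrad}, $\{a_y,U\nabla_xF\,U^*\}\Phi=\cos\theta\,v^{F,y}_x$. Therefore
\[
[a_y,T_\theta]\Phi=(H_Fu^F)_y-\cos\theta\,(\nabla F)^*(1-K)v^{F,y},
\]
and \eqref{eq:stein} follows.

To prove \eqref{eq:steinW} we may take $\sigma=1$. For a $1$-Lipschitz function $\phi$, Stein's equation $g'(t)-tg(t)=\phi(t)-\E\phi(Z)$ has a solution with $|g'|\le1$ and $|g''|\le2$ (\cite[Lemma~2.4]{CGS}). Then $|\Delta_x|\le(D_xF)^2$, and we conclude by the Cauchy--Schwarz inequality and \eqref{eq:mecke}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:BE}}

In this proof $C$ denotes constants depending only on $d,c_0,r_0,p,M,k_0$, which may change from line to line. We write $r^*$ for any quantity of the form $Cr^C$, and $\ee(r)$ for any quantity of the form $C\exp(-r^d/C)$. Products of the form $r^*\ee(r)$, and square roots of $\ee(r)$, are again of the form $\ee(r)$. All bounds are uniform in $\theta$. The proof has six steps.

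\medskip\noindent\emph{Step 1. Decomposition over scales.}
Set $L:=2^{d+2}c_0$ and $\eta:=2^{-d-2}/c_0$. Choose $\varepsilon<1$ with $1/\varepsilon\in\mathbb N$ and $4c_0(2\varepsilon)^d\le2^{-d}\eta$. Define
\[
\xi_{i,r}(\omega):=\xi_i(\omega\cap Q_{i,r})\,\ind\{\omega\text{ is $(i,r)$-regular and }|\omega\cap Q_{i,r}|\le Lr^d\},
\]
and, with $\xi_{i,r_0/2}:=0$,
\[
f_{i,r}:=\xi_{i,r}-\xi_{i,r/2},\qquad F_r:=\sum_{i\in I}f_{i,r}.
\]
Then $f_{i,r}$ depends only on the points in $Q_{i,r}$, and $|f_{i,r}|\le r^*$.

Let $r>r_0$. We call $\omega$ \emph{$t$-safe} at $(i,r)$ if, for both $\ell=r/2$ and $\ell=r$, it has at least $k_0+t$ points in each heavy subcube of $Q_{i,\ell}$ and at most $L\ell^d-t$ points in $Q_{i,\ell}$. By (A2), $f_{i,r}$ vanishes on $0$-safe configurations. We also partition $Q_{i,r}$ into \emph{tiles} of side $2\varepsilon r$, and define two sets of pairs $(\omega,\omega')$:
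\begin{align*}
\cR_{i,r}&:=\{\omega\text{ is not $2$-safe}\},\\
\cR^+_{i,r}&:=\{\omega\text{ is not $(\eta r^d+4)$-safe}\}\cup\{|\omega\cap T|+|\omega'\cap T|>2^{-d}\eta r^d\text{ for some tile }T\}.
\end{align*}
For $r=r_0$ both sets are the whole space.

The expected number of points of $N$ is at least $3\eta r^d$ in each of the above heavy subcubes, and at most $L\ell^d/4$ in $Q_{i,\ell}$. For large $r$ it is at most $2^{-d}\eta r^d/4$ in each tile. Chernoff's bounds give
\begin{equation}\label{eq:rare}
\PP\bigl((N,N')\in\cR^+_{i,r}\bigr)\le\ee(r),
\end{equation}
and the same holds if $4$ is replaced by $5$ in the definition of $\cR^+_{i,r}$. In particular, $F=\sum_rF_r$ almost surely and in $L^2$.

It therefore suffices to prove the theorem for $F=\sum_{r\le r_{\max}}F_r$, with constants independent of $r_{\max}$. This functional is bounded and local. Keeping it fixed, we use Lemma~\ref{le:reduction} to replace $K$ by a projection of finite rank. For large $m$, the finitely many heavy subcubes keep at least three quarters of their mass, so the above bounds on expected numbers and \eqref{eq:rare} remain valid.

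\medskip\noindent\emph{Step 2. Estimates at one scale.}
Let $f=f_{i,r}$, $Q=Q_{i,r}$ and $\cR=\cR_{i,r}$. The differences $D_x\xi_{i,\ell}(\omega)$ and $D^2_{x,y}\xi_{i,\ell}(\omega)$ vanish unless the added points lie in $Q_{i,\ell}$ and $|\omega\cap Q_{i,\ell}|\le L\ell^d$. Hence the sums defining $\Gamma_qf$, and those defining $\Lambda_y$ and $\Theta_x$ for $G=f$, have at most $r^*$ non-zero terms. It follows that
\[
\Gamma_qf\le r^*\ind_\cR\quad(1\le q\le8),\qquad(D_xf)^2+\Theta_x\le r^*\ind_Q(x)\ind_\cR .
\]
So $\|\nabla f\|\le r^*$ and, by Lemma~\ref{le:calculus}$(i)$,
\begin{equation}\label{eq:local}
\|H_fu\|^2+\|(\nabla f)^*u\|^2\le r^*\int_Q\|u_x\|_{(r)}^2\,\nu(\d x),\qquad\text{where }\|\Psi\|_{(r)}:=\max_{i\in I}\|\ind_{\cR_{i,r}}\Psi\|.
\end{equation}

The operator $B_i:=\partial_\psi f_{i,r}=[a(\ind_{Q_{i,r}}\psi),f_{i,r}]$ has norm at most $r^*\|\ind_{Q_{i,r}}\psi\|$. Both $B_i$ and $B_i^*$ vanish on vectors supported outside $\cR_{i,r}$. If $Q_{i,r}$ and $Q_{j,r}$ are disjoint, then $\{B_i^*,B_j\}=0$. Since each cube meets at most $r^*$ others,
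\[
\|\partial_\psi F_r\,\Psi\|^2+\|(\partial_\psi F_r)^*\Psi\|^2=\sum_{i,j}\langle\Psi,\{B_i^*,B_j\}\Psi\rangle\le r^*\sum_i\bigl(\|B_i\Psi\|^2+\|B_i^*\Psi\|^2\bigr).
\]
Consequently,
\begin{equation}\label{eq:odd}
\|\partial_\psi F_r\,\Psi\|+\|(\partial_\psi F_r)^*\Psi\|\le r^*\|\psi\|\,\|\Psi\|_{(r)} .
\end{equation}

Now let $X$ be either $\mathcal W_r:=\sum_i\ind_{\cR^+_{i,r}}$ or $\Gamma_2F_r$. In both cases $X=\sum_iX_i$, where $X_i$ depends only on the points in $Q_{i,3r}$ and $|X_i|\le r^*\ind_{\cR^+_{i,r}}$. For $\Gamma_2F_r$, take $X_i=\sum_{x\in\omega}(D_xf_{i,r}\,D_xF_r)(\omega\setminus x)$. By \eqref{eq:rare}, $\E X\le n\,\ee(r)$.

The pair $(N,N')$ is a determinantal process on $\widehat E$ with a projection kernel, so the Poincar\'e inequality in \eqref{eq:poincare} applies to it. Removing one point can change $X_i$ only if this point lies in $Q_{i,3r}$ and the enlarged event mentioned after \eqref{eq:rare} occurs. By the Cauchy--Schwarz inequality and (A1), we get $\Var(X)\le n\,\ee(r)$. As $U\Phi=\Phi$, for every functional $0\le\chi\le1$ we deduce
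\begin{equation}\label{eq:weights}
|\langle UX\Phi,\chi\Phi\rangle|\le\E X\,\E\chi+\sqrt{\Var(X)\,\E\chi}\le\ee(r)\,(n\,\E\chi+1).
\end{equation}
Since $\sum_r1/r\le2$, Jensen's inequality gives $\Gamma_qF\le C\sum_rr^q\,\Gamma_qF_r\le\sum_rr^*\mathcal W_r$. So \eqref{eq:weights} with $\theta=0$ yields
\begin{equation}\label{eq:moments}
\E[\chi\,\Gamma_qF]\le C(n\,\E\chi+1),\qquad2\le q\le8 .
\end{equation}
In particular $\sigma^2\le Cn$ and $\|u^F\|^2\le Cn$.

\medskip\noindent\emph{Step 3. Interaction of two scales.}
Let $r,r'$ be scales and $s:=\max(r,r')$. We show that
\begin{equation}\label{eq:two}
\|u^{F_{r'}}_x\|_{(r)}\le\ee(s)\kappa(x),\qquad\|v_x^{F_{r'},y}\|_{(r)}\le\ee(s)\kappa(x)\kappa(y).
\end{equation}
By \eqref{eq:slater} and \eqref{eq:split}, it suffices to prove $\|UA\Phi\|_{(r)}\le\ee(s)$ when $A$ is one of
\[
D_xF_{r'}\,a(\psi_1),\qquad D^2_{x,y}F_{r'}\,a(\psi_2)a(\psi_1),\qquad\partial_{\psi_1}F_{r'},
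\]
where $\psi_1,\psi_2$ are unit vectors. In each case $\|A\|\le(r')^*$, by \eqref{eq:odd} in the last one.

Suppose first that $r'>\varepsilon r$. In the first two cases $A$ is a sum of at most $(r')^*$ terms, and the term coming from $f_{j,r'}$ vanishes on vectors supported outside $\cR^+_{j,r'}$. In the last case we use \eqref{eq:odd}. By \eqref{eq:rare} we get $\|A\Phi\|\le\ee(r')$, which suffices since $r'\ge\varepsilon s$.

Suppose now that $r'\le\varepsilon r$. The operator $Ua(\psi)U^*$ deletes one particle. If $G$ depends only on the points in $Q_{j,r'}$, then $UGU^*$ only changes labels in this cube. So $UAU^*$ is a sum of operators, each of which deletes at most two particles and changes labels in a single cube $Q_{j,r'}$. Such a cube meets at most $2^d$ tiles of $Q_{i,r}$. Starting from a pair outside $\cR^+_{i,r}$, these operations modify $\omega\cap Q_{i,r}$ by at most $\eta r^d+2$ points, and so they cannot lead into $\cR_{i,r}$. In other words,
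\begin{equation}\label{eq:support}
\ind_{\cR_{i,r}}\,UAU^*=\ind_{\cR_{i,r}}\,UAU^*\,\ind_{\cR^+_{i,r}} .
\end{equation}
Since $U^*\Phi=\Phi$, this and \eqref{eq:rare} give $\|UA\Phi\|_{(r)}\le\|A\|\,\ee(r)$, which proves \eqref{eq:two}. The same argument proves \eqref{eq:support} for $A=\partial_\psi f_{j,r'}$ with any $\psi$, and hence for $A=\nabla f_{j,r'}$.

\medskip\noindent\emph{Step 4. The Wasserstein bound.}
Write $u=u^{F_{r'}}$ and $v^y=v^{F_{r'},y}$. The vector $(H_{f_{i,r}}u)_y$ vanishes for $y\notin Q_{i,r}$. So by \eqref{eq:local}, \eqref{eq:two} and (A1),
\[
\|H_{F_r}u\|^2\le r^*\sum_i\|H_{f_{i,r}}u\|^2\le n\,\ee(s).
\]
The vector $v_x^y$ vanishes unless $x$ and $y$ lie in a common cube $Q_{j,r'}$, $j\in I$. For fixed $y$, at most $s^*$ indices $i$ therefore contribute to $(\nabla F_r)^*v^y$. By \eqref{eq:local}, \eqref{eq:odd} and \eqref{eq:two},
\[
\|(\nabla F_r)^*v^y\|+\int\|(\partial_{k_x}F_r)^*v_x^y\|\,\nu(\d x)\le\ee(s)\,\kappa(y)\,\ind\Bigl\{y\in\bigcup_{j\in I}Q_{j,r'}\Bigr\}.
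\]
By \eqref{eq:split} we conclude that $V_\theta(F_r,F_{r'})\le\sqrt n\,\ee(s)$. Summing over $r$ and $r'$,
\begin{equation}\label{eq:V}
V_\theta(F,F)\le C\sqrt n .
\end{equation}
Since $\sqrt n/\sigma^2\le Cn/\sigma^3$, the bound on $d_{\rm W}(F)$ follows from \eqref{eq:steinW} and \eqref{eq:moments}.

\medskip\noindent\emph{Step 5. Anti-concentration in the state $u^F$.}
From now on we subtract $\E F$ from $F$. We may assume $\sigma\ge1$, as otherwise the bound on $d_{\rm K}(F)$ is trivial. Fix $z\in\R$. For $\lambda\ge1$ define
\[
R_\lambda:=\frac{\lambda}{F-z+\mathrm i\lambda},\qquad S(\lambda):=n\Bigl(\frac\lambda\sigma+d_{\rm K}(F)\Bigr).
\]
The function $t\mapsto\lambda^2/((t-z)^2+\lambda^2)$ has integral $\pi\lambda$ and total variation $2$. Together with $1\le Cn/\sigma$, this gives
\begin{equation}\label{eq:smallball}
n\,\E|R_\lambda|^2+1\le C\,S(\lambda).
\end{equation}
We claim that
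\begin{equation}\label{eq:anti}
\|R_\lambda u^F\|^2\le C\,S(\lambda).
\end{equation}

Fix a scale $r'$ and set $B:=U\nabla F_{r'}U^*$. The commutator $[f_{i,r},U\nabla_xf_{j,r'}U^*]$ vanishes unless $x\in Q_{j,r'}$ and $Q_{i,r}$ meets $Q_{j,r'}$. With $s=\max(r,r')$, it follows that
\[
\|[F_r,B]\Psi\|^2\le s^*\sum_{Q_{i,r}\cap Q_{j,r'}\ne\emptyset}\|[f_{i,r},U\nabla f_{j,r'}U^*]\Psi\|^2 .
\]
The right-hand side is always at most $s^*n\|\Psi\|^2$. If $r'\le\varepsilon r$, it is at most $r^*\langle\Psi,\mathcal W_r\Psi\rangle$ by \eqref{eq:support}. Let $\mu\ge1$ and $R:=R_\mu$, so that $|R|\le1$. Summing over $r$ and using \eqref{eq:weights} and \eqref{eq:smallball}, we get
\begin{equation}\label{eq:comm}
\|[F,B]R\Phi\|+\|[F,B]|R|^2\Phi\|\le(r')^*\sqrt{S(\mu)} .
\end{equation}
Since $B^*B\Phi=U\,\Gamma_2F_{r'}\,\Phi$, we have
\[
\|RB\Phi\|^2=\langle U\,\Gamma_2F_{r'}\,\Phi,|R|^2\Phi\rangle+\langle B\Phi,[|R|^2,B]\Phi\rangle ,
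\]
and the resolvent identity gives
\[
[|R|^2,B]=-\mu^{-1}\bigl(|R|^2[F,B]R+\overline R\,[F,B]|R|^2\bigr).
\]
By \eqref{eq:weights}, \eqref{eq:smallball} and \eqref{eq:comm},
\[
\|RB\Phi\|^2\le\ee(r')S(\mu)+\mu^{-1}(r')^*\,\|RB\Phi\|\sqrt{S(\mu)} .
\]
Hence $\|R_\mu B\Phi\|\le\bigl(\ee(r')+C_1(r')^{C_1}/\mu\bigr)\sqrt{S(\mu)}$ for some constant $C_1$.

Choose $\mu:=\lambda(r')^{2C_1+2}$. Then $|R_\lambda|\le|R_\mu|$ and $S(\mu)\le(r')^{2C_1+2}S(\lambda)$. Since $1-K$ is a contraction which commutes with $R_\lambda$,
\[
\|R_\lambda u^{F_{r'}}\|\le\|R_\mu B\Phi\|\le\frac C{r'}\sqrt{S(\lambda)} .
\]
Summing over $r'$ proves \eqref{eq:anti}.

\medskip\noindent\emph{Step 6. The Kolmogorov bound.}
Let $\phi_z$ equal $1$ on $(-\infty,z]$, equal $0$ on $[z+\lambda,\infty)$, and be affine in between. Then
\begin{equation}\label{eq:smoothing}
d_{\rm K}(F)\le\frac\lambda\sigma+\sup_z|\E\phi_z(F)-\E\phi_z(\sigma Z)| .
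\end{equation}
The equation $\sigma^2g'(t)-tg(t)=\phi_z(t)-\E\phi_z(\sigma Z)$ has a solution with $|g|\le2/\sigma$ and $|g'|\le2/\sigma^2$ (\cite[Lemma~2.4]{CGS}). Differentiating the equation gives
\[
|g''(t)|\le2\sigma^{-3}+2\sigma^{-4}|t|+\sigma^{-2}\lambda^{-1}\ind_{[z,z+\lambda]}(t).
\]
Write $D:=|D_xF(\omega)|$ and $\chi:=\min(F^2/\sigma^4,1)$, and let a superscript $+$ denote evaluation at $\omega\cup x$. If the interval between $F$ and $F^+$ meets $[z,z+\lambda]$, then both $|R_\lambda|$ and $|R_\lambda^+|$ are at least $1/(2+D)$. We use Taylor's formula when $|F^+|\le\sigma^2$, and the bound $|\Delta_x|\le4D/\sigma^2$ otherwise. This gives
\[
|\Delta_x|\le\frac{4}{\sigma^3}\bigl(1+\sigma\sqrt{\chi^+}\bigr)(D+D^3)+\frac{D^2(2+D)^2}{\sigma^2\lambda}\,|R_\lambda^+|\,|R_\lambda| .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:mecke}, $\int|\langle\Delta_xa_x\Phi,u^F_x\rangle|\,\nu(\d x)$ is at most
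\[
\frac C{\sigma^3}\,\E\bigl[(1+\sigma^2\chi)(\Gamma_2F+\Gamma_6F)\bigr]^{1/2}\|u^F\|+\frac C{\sigma^2\lambda}\,\E\bigl[|R_\lambda|^2(\Gamma_4F+\Gamma_8F)\bigr]^{1/2}\|R_\lambda u^F\| .
\]
Since $\E\chi\le\sigma^{-2}$ and $\sigma^2\le Cn$, the first term is at most $Cn/\sigma^3$ by \eqref{eq:moments}. The second is at most $CS(\lambda)/(\sigma^2\lambda)$ by \eqref{eq:moments}, \eqref{eq:smallball} and \eqref{eq:anti}. Combining this with \eqref{eq:stein}, \eqref{eq:V} and \eqref{eq:smoothing}, we obtain a constant $C_2$ such that
\[
d_{\rm K}(F)\le\frac\lambda\sigma+C_2\frac n{\sigma^3}+\frac{C_2\,n}{\sigma^2\lambda}\,d_{\rm K}(F)\qquad\text{for all }\lambda\ge1 .
\]
The choice $\lambda:=\max(1,2C_2n/\sigma^2)\le Cn/\sigma^2$ completes the proof.\hfill$\square$

\subsection{Proofs of Corollaries \ref{cor:UST}, \ref{cor:geom} and \ref{cor:CUE}}

\begin{proof}[Proof of Corollary~\ref{cor:UST}]
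The uniform spanning tree is a determinantal process on the set of edges, with a projection kernel of rank $|V|-1$ (\cite{BP}). Condition \eqref{eq:hyp} holds with $\alpha=2$, with $h(e,e')$ equal to twice the number of common endpoints of $e$ and $e'$, and with $\beta=4\delta$. Since $\delta\ge1$ and $\sigma^2\le4|V|$, the claim follows from Theorem~\ref{thm:second}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geom}]
Let $\xi_i(\omega)$ be the sum of $\xi(x,\omega)$ over $x\in\omega\cap(i+[0,1)^d)$. In case (a), assumption (A2) holds with $k_0=0$.

In cases (b) and (c), take $r_0=8$, $M>8\sqrt d$ and $k_0=k+1$, with $k=1$ in case (c). Take $c_0$ so large that (A1) holds and all subcubes are heavy. Let $\omega$ be $(i,r)$-regular and let $x\in\omega\cap(i+[0,1)^d)$. An open ball of radius at least $r/8$ with $x$ on its boundary contains a subcube of $Q_{i,r}$, and hence at least $k+1$ points of $\omega$. Therefore the Voronoi cell of $x$, and every point having $x$ among its $k$ nearest neighbours, lie within distance $r/8$ of $x$. So do the $k$ nearest neighbours of $x$.

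The same holds for $\omega\cap Q_{i,r}$, so in both configurations the score of $x$ is determined by the points within distance $r/4$ of $x$. Ties are broken lexicographically. The edges at $x$ have length at most $r$, and the convex Voronoi cell has surface at most $Cr^{d-1}$. This proves (A2), for $c_0$ and $p$ large enough.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CUE}]
The rescaled eigenangles form a determinantal process on $\R/n\mathbb Z$ with the projection kernel $K(x,y)=n^{-1}\sum_{j=0}^{n-1}e^{2\pi\mathrm ij(x-y)/n}$. The functional $F=F_n$ counts the points $x\in\omega$ with $\omega\cap(x,x+s]=\emptyset$. We have $|D_xF|\le1$, and $D^2_{x,y}F=0$ when $x$ and $y$ are more than $s$ apart. So \eqref{eq:poincare} gives
\begin{equation}\label{eq:cuevar}
\frac{\mathcal E(F)^2}{(1+8s)n}\le\Var(F)\le n .
\end{equation}
Let $0<t<\min(s/2,1)$, and let $\tau$ be the translation by $t$ in the variable $x$. Then $\|(\tau-1)K\|\le2\pi t$. For $w:=\nabla F\,\Phi$ it follows that
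\[
\|(\tau-1)w\|\le2\sqrt{\mathcal E(F)}+2\pi t\sqrt n .
\]
On the other hand,
\[
w_{x+t}-w_x=(D_{x+t}F-D_xF)\,a_x\Phi+D_{x+t}F\,(a_{x+t}-a_x)\Phi .
\]
Since $x\mapsto a_x\Phi$ is in the range of $K$, the last term has norm at most $2\pi t\sqrt n$. By \eqref{eq:mecke},
\begin{equation}\label{eq:cueJ}
2\sqrt{\mathcal E(F)}\ge\sqrt J-4\pi t\sqrt n,\qquad J:=\E\sum_{x\in N}\bigl|F((N\setminus x)\cup(x+t))-F(N)\bigr|^2 .
\end{equation}
Let $A:=[0,2s+1]$. A point $x$ contributes to $J$ whenever, for some $\ell\in(s-t,s]$, the only points of $N$ in $x-\ell+A$ are $x-\ell$ and $x$. The Janossy density of this event is $\det(1-K_A)$ times a $2\times2$ minor of the kernel $K_A(1-K_A)^{-1}\ge K_A$, where $K_A$ is the restriction of $K$ to $A$. Hence
\[
J\ge n\det(1-K_A)\int_{s-t}^s\bigl(1-|K(0,\ell)|^2\bigr)\,\d\ell .
\]
As $n\to\infty$, $\det(1-K_A)$ tends to a gap probability of the sine process, which is positive. Moreover $|K(0,\ell)|\to|\sin(\pi\ell)/(\pi\ell)|<1$, uniformly on $[s/2,s]$. So $J\ge ctn$ for large $n$, with $c$ independent of $t$. Fixing $t$ small in \eqref{eq:cueJ} and using \eqref{eq:cuevar}, we get $\Var(F)\ge cn$.

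Finally, cut the circle open to $[0,n)\subset\R$, and let $F^0$ be defined by the same formula on the line. Then $F^0$ satisfies (A2) with $k_0=0$, so $d_{\rm K}(F^0)\le C/\sqrt n$ by Theorem~\ref{thm:BE}. Since $|F-F^0|\le1$, the same bound holds for $F$. The lower bound follows from Remark~\ref{re:optimal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cov}}

For finite sets of indices $A,B$, define
\[
\Phi_{A,B}:=\prod_{l\in B}a(e_l)^*\prod_{j\in A}a(\varphi_j)\,\Phi .
\]
These vectors are orthonormal. Since $(\varphi_j)\cup(e_l)$ is an orthonormal basis of $L^2(E)$, those with $|A|=|B|$ span all the states in which the first copy has $m$ particles and the second copy is unchanged. In particular, their closed span contains $F\Phi$ and $G\Phi$.

The operator $U$ replaces each factor in the definition of $\Phi_{A,B}$ by $\cos\theta$ times this factor plus $\sin\theta$ times its primed version. Every term containing a primed factor is orthogonal to all the vectors $\Phi_{A',B'}$, because $a'(e_l)$ and $a'(\varphi_j)^*$ annihilate them. Hence
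\[
\langle\Phi_{A',B'},U\Phi_{A,B}\rangle=(\cos\theta)^{|A|+|B|}\,\ind_{\{A=A',\,B=B'\}} .
\]
Moreover, $a(e_l)\Phi_{A,B}$ equals $\pm\Phi_{A,B\setminus l}$ if $l\in B$, and $0$ otherwise. So for $|A|=|B|=q\ge1$,
\[
\sum_l\langle a(e_l)\Phi_{A',B'},Ua(e_l)\Phi_{A,B}\rangle=q(\cos\theta)^{2q-1}\,\ind_{\{A=A',\,B=B'\}},
\]
while the sum vanishes for $q=0$. Since $2\int_0^{\pi/2}q(\cos\theta)^{2q-1}\sin\theta\,\d\theta=1$, we obtain
\[
\Cov(G,F)=\langle G\Phi,F\Phi\rangle-\langle G\Phi,\Phi\rangle\langle\Phi,F\Phi\rangle
=2\int_0^{\pi/2}\sum_l\langle a(e_l)G\Phi,U_\theta a(e_l)F\Phi\rangle\sin\theta\,\d\theta .
\]
By \eqref{eq:slater}, $a(e_l)F\Phi=\partial_{e_l}F\,\Phi$ is the coefficient of $\nabla F\,\Phi$ along $e_l$. This proves \eqref{eq:cov}.

The operator $\mathcal N:=\sum_la(e_l)^*a(e_l)$ has non-negative integer spectrum, and $\mathcal N\Phi_{A,B}=|B|\Phi_{A,B}$. So $(G-\E G)\Phi$ is orthogonal to the kernel of $\mathcal N$. This proves \eqref{eq:dual}, and also
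\[
\Var(F)\le\langle F\Phi,\mathcal NF\Phi\rangle=\mathcal E(F)\le\E[\Gamma_2F].
\]
For the lower bound in \eqref{eq:poincare}, note that $\mathcal E(F)^2\le\Var(F)\,\|\mathcal NF\Phi\|^2$, and that
\[
\|\mathcal NF\Phi\|^2=\mathcal E(F)+\sum_{l,l'}\|a(e_{l'})a(e_l)F\Phi\|^2 .
\]
Here $a(e_{l'})a(e_l)F\Phi=\{a(e_{l'}),\partial_{e_l}F\}\Phi$. By \eqref{eq:secondgrad} and Bessel's inequality, the last sum is at most $\iint\|D^2_{x,y}F\,a_ya_x\Phi\|^2\,\nu(\d x)\nu(\d y)$. We conclude by applying \eqref{eq:mecke} twice.\hfill$\square$

\section{Appendix}

\subsection{Proof of Lemma~\ref{le:reduction}}

The process $N\cap W$ is determinantal with the trace class kernel $\sum_j\lambda_j\psi_j(x)\overline{\psi_j(y)}$, where the $\psi_j$ are orthonormal in $L^2(W)$. By \cite[Theorem~7]{HKPV}, it can be sampled by first replacing each $\lambda_j$ with an independent Bernoulli variable of mean $\lambda_j$. Truncating the sum at $j=m$ therefore changes the law by at most $\sum_{j>m}\lambda_j$ in total variation. The intensity measures of the truncations increase to $\rho|_W$.

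Now add isolated points $o_1,\dots,o_m$ of unit mass, and set $\varphi_j:=\sqrt{\lambda_j}\,\psi_j+\sqrt{1-\lambda_j}\,\ind_{\{o_j\}}$. These functions are orthonormal, and the kernel of the projection on their span restricts on $W$ to the truncated kernel.\hfill$\square$

\subsection{Proof of Lemma~\ref{le:calculus}}

We may work with a fixed number of particles. We extend $D_xG$ and $u_x$ to $x\in\widehat E$ by zero on label $2$. If each $u_x$ has $q-1$ particles, then for a list $z=(z_1,\dots,z_q)$,
\begin{equation}\label{eq:adjoint}
((\nabla G)^*u)(z)=\frac1{\sqrt q}\sum_{j=1}^q(-1)^{j-1}D_{z_j}G(z\setminus z_j)\,u_{z_j}(z\setminus z_j),
\end{equation}
where $z\setminus z_j$ is the list with its $j$-th entry removed.

\medskip\noindent$(i)$ We apply \eqref{eq:adjoint} to both terms in the definition of $H_G$ and get
\[
(H_Gu)_y(w)=D_yG(w)\,u_y(w)+\sum_{j=1}^{q-1}(-1)^jD^2_{w_j,y}G(w\setminus w_j)\,u_{w_j}(y,w\setminus w_j).
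\]
This vanishes if $D_yG\equiv0$. By antisymmetry we need only consider lists $w$ with distinct entries. By the Cauchy--Schwarz inequality, the squared modulus of the sum is at most
\[
\Lambda_y(w)\sum_{j=1}^{q-1}|D^2_{w_j,y}G(w\setminus w_j)|\,|u_{w_j}(y,w\setminus w_j)|^2 .
\]
We integrate in $(y,w)$. The $q-1$ terms have the same integral. Put $x=w_j$ and $\zeta=(y,w\setminus w_j)$. Since $|u_x(\zeta)|^2$ is symmetric in $\zeta$, the factor $q-1$ can be replaced by a sum over the choice of $y$ among the $q-1$ entries of $\zeta$. The result is $\int\langle u_x,\Theta_xu_x\rangle\,\nu(\d x)$, and $(i)$ follows.

\medskip\noindent$(ii)$ We have $(\partial_\psi F)^*\Psi=(\nabla F)^*u$ with $u_x=\psi(x)\Psi$. Let a superscript $+y$ denote evaluation at $\omega\cup y$. Separating the diagonal and off-diagonal terms in the square of \eqref{eq:adjoint} gives
\begin{align*}
\|(\partial_\psi F)^*\Psi\|^2={}&\int|\psi(x)|^2\|D_xF\,\Psi\|^2\,\nu(\d x)\\
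&-\iint\overline{\psi(x)}\psi(y)\bigl\langle a_y\Psi,(D_xF)^{+y}(D_yF)^{+x}a_x\Psi\bigr\rangle\,\nu(\d x)\nu(\d y),
\end{align*}
whereas
\[
\|\partial_\psi F\,\Psi\|^2=\iint\overline{\psi(x)}\psi(y)\bigl\langle a_y\Psi,D_xF\,D_yF\,a_x\Psi\bigr\rangle\,\nu(\d x)\nu(\d y).
\]
We add these two identities. The claim then follows from the symmetry of $h$ and the bounds
\begin{gather*}
|D_xF\,D_yF-(D_xF)^{+y}(D_yF)^{+x}|\le2\alpha h(x,y),\\
2|\psi(x)\psi(y)|\,\|a_x\Psi\|\,\|a_y\Psi\|\le|\psi(x)|^2\|a_y\Psi\|^2+|\psi(y)|^2\|a_x\Psi\|^2 .
\end{gather*}
\hfill$\square$

\end{document}
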